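\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathcal{H}}
\def\W{\mathcal{W}}
\def\Lip{\operatorname{Lip}}
\def\diam{\operatorname{diam}}

\title[Lifting smooth curves over definable mappings]
{Lifting smooth curves over invariants\\ and over finite definable mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ be a continuous semialgebraic or subanalytic mapping with finite
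fibers on a compact set. We determine exactly how smooth a curve must be to
force all its continuous lifts over $\sigma$ to be absolutely continuous. The
threshold is a {\L}ojasiewicz exponent $\ell$ of $\sigma$. It is attained, and
the derivative of the lift then lies in weak $L^{\ell/(\ell-1)}$.
As consequences, semialgebraic $1/k$-H\"older mappings take $C^{k-1,1}$-curves
to absolutely continuous curves, and the continuous roots of a complex
polynomial of degree $n\ge3$ are absolutely continuous as soon as its
coefficients are in $W^{n,1}$. We also obtain the exact threshold for
absolutely continuous lifting over the invariants of any representation of a
compact Lie group.
\end{abstract}

\maketitle

\section{Introduction}

The following problem goes back to \cite{AKLM}. Let a compact Lie group $G$ act
orthogonally on a Euclidean space $V$, and let
$\sigma=(\sigma_1,\ldots,\sigma_n)$ be a minimal system of homogeneous
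generators of $\R[V]^G$, of maximal degree $d$. The image
$\sigma(V)\subseteq\R^n$ is a model of the orbit space $V/G$. Given a curve $c$
in $\sigma(V)$, how regular can a lift $\bar c$ with $\sigma\circ\bar c=c$ be,
and how many derivatives of $c$ are needed?

Kriegl, Losik, Michor, and Rainer found differentiable lifts of $C^d$-curves
\cite{KLMR2}. In \cite{KLMR3} they bounded the derivative of the lift for
finite groups and polar representations, by reduction to Bronshtein's theorem
on polynomials with only real roots \cite{Br}, and they tabulated the
differentiability that their method requires. Parusi\'nski and Rainer
\cite{PRlift} then proved for all representations that $C^{d-1,1}$-curves have
locally Lipschitz lifts.

For the symmetric group acting on $\C^n$, a lift is a parameterization of the
roots of a complex polynomial. Here the derivative can be unbounded, and
Spagnolo \cite{Sp} asked whether the roots are still absolutely continuous.
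Radicals were studied in \cite{CJS}, and the optimal result for them is due to
Ghisi and Gobbino \cite{GG}. Parusi\'nski and Rainer answered the question in
\cite{PRroots}. In \cite{PRopt} they showed that coefficients in $C^{n-1,1}$
give roots in $W^{1,q}$ for all $q<n/(n-1)$, and in \cite{PRsob} they extended
this to the invariants of finite complex linear groups, with $d$ in place of $n$.

The proofs of these results depend on the algebraic form of $\sigma$: on
homogeneity, and on splitting a polynomial or passing to a slice. They do not
say which property of $\sigma$ makes a lift gain a derivative, nor whether $d$
is the right number for a given representation.

For absolute continuity we answer both questions, and no group is needed.
Let $A$ be a compact semialgebraic or subanalytic set of positive dimension,
and let $\sigma:A\to\R^n$ be a continuous mapping of the same kind with finite
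fibers. There is a least number $\ell\ge1$ such that
\[
\diam\Gamma\le \mathrm{const}\cdot(\diam\sigma(\Gamma))^{1/\ell}
\qquad\text{for all connected }\Gamma\subseteq A
\]
(section \ref{secH}). Write $\Lip^s=C^{m,\beta}$ for $s=m+\beta$,
$0<\beta\le1$. Our main result is theorem \ref{exact}:
\begin{quote}
\emph{Let $s\ge1$. All continuous lifts over $\sigma$ of all $\Lip^s$-curves
are absolutely continuous if and only if $s\ge\ell$. In that case their
derivatives lie in weak $L^{\ell/(\ell-1)}$.}
\end{quote}
Sufficiency is proved in section \ref{secAC}, with an explicit bound and also
for Sobolev curves. Necessity is proved in section \ref{secopt}. In section
\ref{secappl} we deduce that every definable H\"older mapping gains a derivative
along smooth curves in the same way as the radical does. We also obtain a new
proof of the theorem of \cite{PRopt}, with $C^{n-1,1}$ weakened to $W^{n,1}$
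for $n\ge3$. Section \ref{secrep} returns to representations, polar or not.
There the exact threshold is a rational number $\ell(\rho)\le d$, and it can be
much smaller than $d$.

The proof compares a curve with its Taylor polynomials, whose preimages have
bounded complexity. This principle is Yomdin's \cite{Yo}. It implies that a lift
can become steep only by passing through intervals on which its slope changes by
a definite factor (section \ref{secthin}). The new step is to show that such
intervals repel each other over distances much larger than their lengths
(section \ref{secbend}). For this we use Kurdyka's decomposition of definable
sets into quasi-convex pieces. The form of the final estimate is modeled on
\cite{GG}.

Our theorem does not contain the Lipschitz bounds of \cite{Br} and
\cite{PRlift}, which are special to the real case. The exact threshold for
Lipschitz lifts over a representation lies between $\ell(\rho)$ and $d$, and we
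determine it only in examples.

\section{Preliminaries}

\subsection{The setting} \label{setting}
We fix a polynomially bounded o-minimal structure on the real field;
\emph{definable} refers to it. The main examples are the semialgebraic sets,
the globally subanalytic sets, and the structure generated by the latter and all
real power functions. See \cite{vdD} and \cite{DM}. A reader who thinks of
semialgebraic sets and rational exponents will lose no idea.

Let $A$ be a definable set and $\sigma:A\to\R^n$ a continuous definable
mapping. Curves are defined on a compact interval $I=[a,b]$, and they are
\emph{not} assumed to be definable. A \emph{lift} of $c:I\to\R^n$ is a curve
$\bar c:I\to A$ with $\sigma\circ\bar c=c$.

For $s>0$ we always write $s=m+\beta$ with an integer $m$ and $0<\beta\le1$.
Then $\Lip^s$ is the class of $C^m$-curves $c$ for which the $\beta$-H\"older
seminorm $[c]_s$ of $c^{(m)}$ is finite. Thus $\Lip^k=C^{k-1,1}$ for integers
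$k$. For $s>1$ we put
\[
p=\frac{s}{s-1}.
\]
A function $F$ lies in \emph{weak $L^p$} if
$\sup_{\lambda>0}\lambda^p\,|\{|F|>\lambda\}|<\infty$. On a set of finite
measure it then lies in $L^q$ for all $q<p$.

\subsection{Definable families} \label{facts}
We use the following standard facts, see \cite{vdD} and \cite{DM}.
\begin{enumerate}
\item[(a)] In a definable family $(X_\pi)$ the number of connected components
is bounded. The relation ``$x$ and $y$ lie in the same component of $X_\pi$''
is definable in $(\pi,x,y)$.
\item[(b)] The members of a definable family have $C^r$ cell decompositions with
a bounded number of cells. In particular, the domain of each member of a
definable family of functions of one variable splits into boundedly many points
and intervals, and on each interval the function is $C^r$ with derivatives of
constant sign.
\item[(c)] Definable choice holds.
\item[(d)] A definable function of $\eta>0$ either vanishes for small $\eta$ or is
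asymptotic to $\gamma\eta^r$ as $\eta\to0$, where $\gamma\ne0$ and
$\eta\mapsto\eta^r$ is definable.
\end{enumerate}

\subsection{Quasi-convex decomposition} \label{kurdyka}
This result is due to Kurdyka \cite{Ku}; the version for families is in \cite{KP}.

\begin{theorem*}
For a definable family $(X_\pi)$ of subsets of a Euclidean space there are
$M\ge1$ and $N$ with the following property. Each $X_\pi$ is a union of at most
$N$ pieces, and any two points $x,y$ of one piece are joined in that piece by a
path of length at most $M|x-y|$.
\end{theorem*}

\subsection{The preparation theorem} \label{prep}
This is the only place where polynomial boundedness enters the proof of
theorem \ref{main}.

\begin{theorem*}[\cite{DS}, see also \cite{NV}]
Let $F:\R^k\times\R\to\R$ be definable. Then $\R^k\times\R$ is covered by
finitely many definable sets, on each of which
\[
F(\pi,\delta)=\gamma(\pi)\,|\delta-\vartheta(\pi)|^{r}\,U(\pi,\delta),
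\qquad \tfrac12<U<2,
\]
with definable functions $\gamma$, $\vartheta$, $U$ and a constant $r\in\R$.
\end{theorem*}

\subsection{Controlled curves} \label{control}
The following notion lets us treat H\"older and Sobolev curves together.
A \emph{weight with constant $B$} is a locally integrable function $W$ on $\R$,
bounded below by a positive number, such that
\begin{equation} \label{A1}
\frac1{|J|}\int_JW\le B\operatorname*{ess\,inf}_JW
\qquad\text{for all bounded intervals }J.
\end{equation}
Let $s>1$. A $C^1$-curve $c:I\to\R^n$ is \emph{$s$-controlled by $W$} if for
almost every $t\in(-\infty,b)$ there is a polynomial curve $P$ of degree at most
$m$ with
\begin{equation} \label{taylor}
|c'(v)-P'(v)|\le\big(W(t)(v-t)\big)^{s-1}
\qquad\text{for all }v\in I,\ v\ge t.
\end{equation}

\begin{lemma*}
\emph{(1)} A $\Lip^s$-curve $c$ is $s$-controlled by any constant
$W>[c]_s^{1/(s-1)}$.

\emph{(2)} Let $s\ge3$ be an integer, and let the distributional derivative
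$c^{(s-1)}$ have finite total variation $\Lambda$. Then for each $\epsilon>0$
the curve $c$ is $s$-controlled by a weight, with $B$ depending only on $s$, such
that
\[
\int_IW\le C_s\,|I|^{(s-2)/(s-1)}\Lambda^{1/(s-1)}+\epsilon|I|.
\]
\end{lemma*}

\begin{proof}
Take for $P$ the Taylor polynomial of degree $m$ at $\max\{t,a\}$, using
derivatives from the right. Then (1) is Taylor's formula.

In (2) let $\nu$ be the variation measure of $c^{(s-1)}$ and $\nu^*$ its
uncentered Hardy--Littlewood maximal function. We have
$|c^{(s-1)}(v)-P^{(s-1)}(v)|\le\nu^*(t)(v-t)$. Integration gives \eqref{taylor}
with $W=(\nu^*)^{1/(s-1)}+\epsilon$. Since $1/(s-1)<1$, this function satisfies
\eqref{A1} by the theorem of Coifman and Rochberg \cite{CR}. The bound for its
integral follows from the maximal inequality
$|\{\nu^*>\lambda\}|\le2\Lambda/\lambda$.
\end{proof}

\section{Property $(\H)$} \label{secH}

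\subsection{Property $(\H)$} \label{propH}
Let $g:A\to\R^k$ be a second continuous definable mapping. The pair
$(\sigma,g)$ has \emph{property $(\H_s)$}, with constant $H$, if
\[
\diam g(\Gamma)\le H\,(\diam\sigma(\Gamma))^{1/s}
\qquad\text{for all connected }\Gamma\subseteq A.
\]
If $g$ is the identity of $A$, we say that $\sigma$ has property $(\H_s)$.

\begin{example*}
(a) If $g$ is H\"older of order $1/s$, then $(\mathrm{id}_A,g)$ has property
$(\H_s)$.

(b) Let $Q_y(z)=z^n+\sum_{j=1}^n y_jz^{n-j}$, and let $A$ be the set of
$(y,z)\in\C^n\times\C$ with $Q_y(z)=0$ and $y$ in a fixed closed ball. Put
$\sigma(y,z)=y$ and $g(y,z)=z$. Suppose that $\Gamma$ is connected,
$\diam\sigma(\Gamma)=\eta$, and $y\in\sigma(\Gamma)$. Then $|Q_y|\le C\eta$ on
$g(\Gamma)$. So the connected set $g(\Gamma)$ is covered by the $n$ discs of
radius $(C\eta)^{1/n}$ around the roots of $Q_y$, and $(\sigma,g)$ has property
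$(\H_n)$.
\end{example*}

\begin{proposition} \label{ell}
Let $A$ be compact and of positive dimension, and let $\sigma$ have finite
fibers. Then there is a number $\ell=\ell(\sigma)\ge1$ such that $\sigma$ has
property $(\H_s)$ if and only if $s\ge\ell$. The function $t\mapsto t^\ell$ is
definable. In particular, $\ell$ is rational in the semialgebraic and
subanalytic cases.
\end{proposition}

\begin{proof}
Let $\omega(\eta)$ be the supremum of the diameters of the components of the sets
$\{x\in A:|\sigma(x)-y|\le\eta\}$, $y\in\R^n$. This function is definable by
\ref{facts}(a). It tends to $0$ with $\eta$. Otherwise a Hausdorff limit of such
components would be a connected subset of a fiber with more than one point.
Moreover, $A$ contains a regular $C^1$-arc along which $\sigma$ is $C^1$, so
$\omega(\eta)/\eta$ is bounded below near $0$. By \ref{facts}(d),
\begin{equation} \label{omega}
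\omega(\eta)\sim\gamma\,\eta^{1/\ell}\qquad(\eta\to0)
\end{equation}
with $\gamma>0$ and $\ell\ge1$.

Every connected $\Gamma$ with $\diam\sigma(\Gamma)\le\eta$ lies in one of the
above components, and the $\sigma$-image of each component has diameter at most
$2\eta$. Since $A$ is bounded, the assertion follows from \eqref{omega}.
\end{proof}

\begin{lemma} \label{fibers}
Let $s>1$, let $g$ be real valued, and let $(\sigma,g)$ have property $(\H_s)$
with $H=1$. There is an $N_1$ such that, for all $y$ and $\eta>0$, the set
$\{g(x):x\in A,\ |\sigma(x)-y|\le\eta\}$ is a union of at most $N_1$ intervals of
length at most $2\eta^{1/s}$.
\end{lemma}

\begin{proof}
Apply $(\H_s)$ to the components of $\{x:|\sigma(x)-y|\le\eta\}$. Their number
is bounded by \ref{facts}(a).
\end{proof}

\section{Thin sets in the plane} \label{secthin}

Call $T\subseteq\R^2$ \emph{$\theta$-thin} if it contains no vertical segment of
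length greater than $\theta$. Lemma \ref{fibers} will confine the graph of a
lift to thin definable sets. We need two properties of such sets.

\begin{lemma} \label{bands}
For a definable family $(T_\pi)$ of subsets of $\R^2$ there is an $N_0$ with the
following property. Let $T_\pi$ be $\theta$-thin and $\mu>0$. Then there is a set
$F\subseteq\R$ of at most $N_0$ points such that, for every interval $J$ disjoint
from $F$ and every connected $\Gamma\subseteq T_\pi\cap(J\times\R)$, one of the
two inequalities
\[
|y-y'|\le\mu|v-v'|+\theta,\qquad |y-y'|\ge\mu|v-v'|-\theta
\]
holds for all pairs $(v,y),(v',y')\in\Gamma$.
\end{lemma}

\begin{proof}
Take a $C^1$ cell decomposition of the plane compatible with $T_\pi$. It gives a
finite set $F$ and, over each component of $\R\setminus F$, finitely many
$C^1$-functions $\xi_1<\xi_2<\cdots$. Over such a component $T_\pi$ is a union of
graphs of the $\xi_i$ and of open bands between consecutive graphs. No unbounded
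band occurs, since $T_\pi$ is thin. Enlarge $F$ so that each $|\xi_i'|-\mu$ has
constant sign on each component. By \ref{facts}(b) the size of $F$ is bounded
independently of $\pi$ and $\mu$.

The connected set $\Gamma$ lies in a union of consecutive cells contained in
$T_\pi$. If $\xi_i$ is the lower boundary of this union, then
$0\le y-\xi_i(v)\le\theta$ on $\Gamma$. Either $|\xi_i'|\le\mu$ on $J$ or
$|\xi_i'|>\mu$ on $J$, and the mean value theorem gives the claim.
\end{proof}

The second lemma says that a function which falls through a long range of
values inside a thin set must fall quickly somewhere.

\begin{lemma} \label{drop}
For a definable family $(Q_\pi)$ of subsets of $(0,\infty)\times\R$ there are an
integer $j_0$ and $L>1$ with the following property. Let $Q_\pi$ be
$\lambda$-thin, $\lambda>0$. Let $\Delta:[\delta_0,\delta_1]\to\R$ be continuous
with graph in $Q_\pi$, and suppose that
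$\Delta(\delta_0)\ge2\cdot4^{j_0}\lambda$ and $\Delta(\delta_1)\le\lambda$.
Then there are $\mu\in\{4\lambda,4^2\lambda,\ldots,4^{j_0}\lambda\}$ and
$\delta,h\in[\delta_0,\delta_1]$ such that
\[
\delta<h\le L\delta,\qquad\Delta(\delta)=2\mu,\qquad\Delta(h)=\mu/2.
\]
\end{lemma}

\begin{proof}
The boundary points of the vertical fibers of $Q_\pi$ are among the values of
finitely many definable functions $F_i(\pi,\delta)$. If $(\delta,y)\in Q_\pi$ and
$y\ge2\lambda$, then $y/2\le F_i(\pi,\delta)\le2y$ for some $i$, by thinness.
Apply theorem \ref{prep} to all $F_i$. For fixed $\pi$ we get a list of triples
$(\gamma,\vartheta,r)$, whose length and whose exponents $r$ do not depend on
$\pi$. For $\mu=4^j\lambda$, $j\ge1$, the set
$D_j=\{\delta:\mu/2\le\Delta(\delta)\le2\mu\}$ is covered by the corresponding
sets
\begin{equation} \label{level}
\{\delta>0:\ \mu/8\le\gamma|\delta-\vartheta|^r\le8\mu\}.
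\end{equation}
We may discard the triples with $\gamma\le0$.

If $r=0$, then \eqref{level} is empty for all but at most four values of $j$.
If $r\ne0$, it has the form $\{\delta>0:\tau\le|\delta-\vartheta|\le\Lambda\tau\}$,
where $\Lambda=64^{1/|r|}$ and $\tau$ is proportional to $4^{j/r}$. The number
of $j$ with $\tau/2\le|\vartheta|\le2\Lambda\tau$ is bounded in terms of $r$.
For all other $j$ the set \eqref{level} lies in $[\tau/2,2\Lambda\tau]$ or in
$[|\vartheta|/2,2|\vartheta|]$.

Hence there are $j_0$ and $L$, independent of $\pi$, $\lambda$, and $\Delta$, such
that $\int_{D_j}d\delta/\delta\le\log L$ for some $j\le j_0$. By continuity $D_j$
contains an interval $[\delta,h]$ with $\Delta(\delta)=2\mu$ and
$\Delta(h)=\mu/2$. Thus $h\le L\delta$.
\end{proof}

\section{Bends of a lift} \label{secbend}

In this section $s>1$, the function $t\mapsto t^s$ is definable, $g$ is real
valued, and $(\sigma,g)$ has property $(\H_s)$ with $H=1$. We fix $L>1$.
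Let $\bar c:I\to A$ be continuous, let $c=\sigma\circ\bar c$ be $C^1$, and put
$f=g\circ\bar c$.

\subsection{Bends} \label{bends}
Let $\mu>0$. We say that a set $T\subseteq\R^2$ \emph{has a $\mu$-bend over}
$[u,u+h]$ if some component of $T\cap([u,u+h]\times\R)$ contains points
$(u,y_0)$, $(u+\delta,y_1)$, $(u+h,y_2)$ with
\[
h/L\le\delta\le h,\qquad|y_1-y_0|\ge2\mu\delta,\qquad|y_2-y_0|\le\mu h/2.
\]
This property passes to larger sets, and in a definable family it is a definable
condition, by \ref{facts}(a). If it holds for the graph of $f$, we call
$[u,u+h]$ a \emph{$\mu$-bend of $f$}.

The first inequality in lemma \ref{bands} applied to $y_0,y_1$ gives
$\theta\ge\mu h/L$. The second one applied to $y_0,y_2$ gives $\theta\ge\mu h/2$.
So, in the situation of that lemma,
\begin{equation} \label{nobend}
\text{$T_\pi$ has no $\mu$-bend over $[u,u+h]$ if $[u,u+h]\cap F=\emptyset$ and
$\theta<\mu h/(2L)$.}
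\end{equation}

The next proposition is the heart of the proof. Think of a $\mu$-bend of length
$h$ as being visible from a distance of order $\mu^ph$. Then only boundedly many
bends are visible from one point.

\begin{proposition} \label{count}
There are constants $K\ge1$, $0<\varepsilon<1/L$, and $N$, depending only on
$(\sigma,g)$, $s$, and $L$, with the following property. Let $t\in\R$ and
$W_0>0$, and let $P$ be a polynomial curve of degree at most $m$ with
\[
|c'(v)-P'(v)|\le(W_0(v-t))^{s-1}\qquad\text{for }v\in I,\ v\ge t.
\]
Let $[u_i,u_i+h_i]$ be $\mu$-bends of $f$ such that
$|u_i-u_j|\ge K\max\{h_i,h_j\}$ for $i\ne j$, and
\[
Kh_i\le u_i-t\le\varepsilon\mu^ph_i/W_0\qquad\text{for all }i.
\]
Then there are at most $N$ of these bends.
\end{proposition}

\begin{proof}
The substitution $v\mapsto t+W_0^{-1/p}v$ replaces $\mu$ by $W_0^{-1/p}\mu$ and
reduces to the case $t=0$, $W_0=1$. So
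\begin{equation} \label{rem}
|(c-P)'(v)|\le v^{s-1}\qquad(v\in I,\ v\ge0).
\end{equation}

\emph{Step 1: The constants.}
For a polynomial curve $P_1$ of degree at most $m$ and $\eta>0$ put
\[
T(P_1,\eta)=\{(v,g(x)):v\in\R,\ x\in A,\ |\sigma(x)-P_1(v)|\le\eta\}.
\]
By lemma \ref{fibers} this set is $2N_1\eta^{1/s}$-thin. Let $N_0$ be the constant
of lemma \ref{bands} for this definable family, and put $R=3(N_0+1)$.

Let $S$ be the set of $(u,h,w)\in(0,\infty)^2\times\R^n$ such that
\begin{enumerate}
\item[(i)] $Kh\le u\le\varepsilon\mu^ph$;
\item[(ii)] $T(P+w,\,h(2u)^{s-1})$ has a $\mu$-bend over $[u,u+h]$.
\end{enumerate}
We measure lengths in $S$ by the Euclidean metric in the coordinates
\[
(z,\zeta,w)=(u^s,\,Ku^{s-1}h,\,w).
\]
In these coordinates the sets $S$ form a definable family, with parameters $P$,
$\mu$, $K$, and $\varepsilon\mu^p$. Theorem \ref{kurdyka} gives constants $M$
and $N$ that are valid for all values of the parameters. Now we fix
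$K=s2^{s+2}MR$, and then $\varepsilon>0$ such that
\begin{equation} \label{eps}
2N_1K^{1/s}\varepsilon^{1/p}<2^{-s-1}/L.
\end{equation}

\emph{Step 2: Two bends in one piece.}
Put $w_i=c(u_i)-P(u_i)$. By \eqref{rem} we have
$|c(v)-P(v)-w_i|\le h_i(2u_i)^{s-1}$ on $[u_i,u_i+h_i]$. So the graph of $f$ over
this interval lies in the set appearing in (ii), and $(u_i,h_i,w_i)\in S$.

Suppose that there are more than $N$ bends. Then two of these points, say with
$u_1<u_2$, lie in the same piece of $S$. Put $Z=u_2^s-u_1^s$. Then
$|w_2-w_1|\le Z$ by \eqref{rem}, and
\[
Z\ge u_2^{s-1}(u_2-u_1)\ge Ku_2^{s-1}\max\{h_1,h_2\}\ge\max\{\zeta_1,\zeta_2\}.
\]
So the two points have distance at most $2Z$. They are joined in $S$ by a path
$(z,\zeta,w)(\tau)$, $0\le\tau\le\tau_*$, parameterized by arc length, with
$\tau_*\le2MZ$.

\emph{Step 3: A part of the path on which $h$ and $w$ hardly change.}
Let $\tau_0$ be a point where $\varphi(\tau)=z(\tau)-\tau/(4M)$ is minimal, and
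mark the values at $\tau_0$ by the index $0$. Then
\begin{equation} \label{sun}
\tau-\tau_0\le4M\,(z(\tau)-z_0)\qquad(\tau\ge\tau_0).
\end{equation}
Moreover,
\[
z(\tau_*)-z_0\ge\varphi(\tau_*)-\varphi(0)\ge Z/2,
\qquad \zeta_0\le\zeta_1+\tau_*\le4MZ.
\]
Since $Rh_0\le Kh_0\le u_0$, the choice of $K$ yields
\[
(u_0+Rh_0)^s-u_0^s\le s(2u_0)^{s-1}Rh_0=\frac{\zeta_0}{8M}\le\frac Z2 .
\]
Hence there is a first time $\tau_1>\tau_0$ with $u(\tau_1)=u_0+Rh_0$, and
$\tau_1-\tau_0\le\zeta_0/2$ by \eqref{sun}. On $[\tau_0,\tau_1]$ we therefore have
\[
u_0\le u\le2u_0,\qquad|\zeta-\zeta_0|\le\zeta_0/2,\qquad|w-w_0|\le\zeta_0/2.
\]
It follows that, on the same interval,
\begin{equation} \label{hrange}
2^{-s}h_0\le h\le2h_0,\qquad h(2u)^{s-1}=2^{s-1}\zeta/K\le\zeta_0/2.
\end{equation}

\emph{Step 4: The contradiction.}
For $\tau\in[\tau_0,\tau_1]$ all the sets in (ii) are contained in the single set
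$T=T(P+w_0,\zeta_0)$. So $T$ has a $\mu$-bend over $[u(\tau),u(\tau)+h(\tau)]$ for
each such $\tau$. By (i) and $p(s-1)=s$,
\[
\zeta_0=Ku_0^{s-1}h_0\le K\varepsilon^{s-1}(\mu h_0)^s .
\]
Thus $T$ is $\theta$-thin with $\theta=2N_1K^{1/s}\varepsilon^{1/p}\mu h_0$, and
$\theta<\mu h(\tau)/(2L)$ by \eqref{eps} and \eqref{hrange}.

Let $F$ be the set given by lemma \ref{bands} for $T$ and $\mu$. One of the
$N_0+1$ disjoint intervals $[u_0+3ih_0,\,u_0+(3i+2)h_0]$, $0\le i\le N_0$, misses
$F$. Its left end point equals $u(\tau)$ for some $\tau\in[\tau_0,\tau_1]$, and
then it contains $[u(\tau),u(\tau)+h(\tau)]$. This contradicts \eqref{nobend}.
\end{proof}

\section{Absolutely continuous lifts} \label{secAC}

\begin{theorem} \label{main}
Let $s>1$ be such that $t\mapsto t^s$ is definable, and let $(\sigma,g)$ have
property $(\H_s)$ with constant $H$. Let $\bar c:I\to A$ be continuous, and let
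$c=\sigma\circ\bar c$ be $s$-controlled by a weight $W$ with constant $B$.
Then $f=g\circ\bar c$ is absolutely continuous, and for all $\lambda>0$
\begin{equation} \label{weak}
|\{t\in I:|f'(t)|>\lambda\}|\le
C\Big(\frac H\lambda\Big)^{p}\Big(\|c'\|_\infty^{1/(s-1)}+\int_IW\Big).
\end{equation}
The constant $C$ depends only on $(\sigma,g)$, $s$, and $B$. It can be chosen
uniformly when $(\sigma,g)$ varies in a definable family.
\end{theorem}

\begin{proof}
The constants used below come from \ref{facts}, \ref{kurdyka}, and \ref{prep}, so
they are uniform in definable families. Passing to the components of $g/H$, we may
assume that $g$ is real valued and $H=1$. Put
$\kappa=\|c'\|_\infty^{1/(s-1)}$ and
\[
f^*(t)=\sup_{0<\delta\le b-t}\frac{|f(t+\delta)-f(t)|}{\delta}\qquad(a\le t<b).
\]
This function is lower semicontinuous. It suffices to prove \eqref{weak} with
$f^*$ in place of $|f'|$. For then $f^*\in L^q$ for $1<q<p$, so the difference
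quotients of $f$ are bounded in $L^q$. Hence the continuous function $f$ lies in
$W^{1,q}$, and $|f'|\le f^*$ almost everywhere.

Property $(\H_s)$, applied to $\Gamma=\bar c([t,t+\delta])$, gives
\begin{equation} \label{hoelder}
\frac{|f(t+\delta)-f(t)|}{\delta}\le\Big(\frac\kappa\delta\Big)^{1/p}.
\end{equation}

\emph{Step 1: Steep points are end points of bends.}
Let $t\in[a,b)$ be a point where \eqref{taylor} holds with $W(t)<\infty$, and
normalize $P(t)=c(t)$. Then $|c(t+\delta)-P(t+\delta)|\le W(t)^{s-1}\delta^s$. So
the graph of $\Delta(\delta)=|f(t+\delta)-f(t)|/\delta$ lies in
\[
Q=\Big\{\Big(\delta,\frac{|g(x)-f(t)|}{\delta}\Big):\delta>0,\ x\in A,\
|\sigma(x)-P(t+\delta)|\le W(t)^{s-1}\delta^s\Big\}.
\]
These sets belong to one definable family, whose parameters are $P$ and the numbers
$t$, $f(t)$, $W(t)$. Let $j_0$ and $L$ be the constants of lemma \ref{drop} for
this family. By lemma \ref{fibers}, $Q$ is $2N_1W(t)^{1/p}$-thin.

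Fix $\lambda>0$. The points $t\in I$ with $2N_1W(t)^{1/p}>\lambda$ or
$b-t<\kappa\lambda^{-p}$ form a set of measure at most
\[
\lambda^{-p}\Big((2N_1)^p\int_IW+\kappa\Big).
\]
For almost every other $t$, the set $Q$ is $\lambda$-thin and
$\Delta(b-t)\le\lambda$, by \eqref{hoelder}. If in addition
$f^*(t)>2\cdot4^{j_0}\lambda$, then lemma \ref{drop} shows that $t$ is the left end
point of a $\mu$-bend of $f$, with $\mu=4^j\lambda$ and $1\le j\le j_0$.

Let $E_\mu$ be the set of left end points of $\mu$-bends of $f$. It remains to
show that its outer measure satisfies
\begin{equation} \label{Emu}
|E_\mu|\le C\mu^{-p}\Big(\kappa+\int_IW\Big).
\end{equation}

\emph{Step 2: The measure of $E_\mu$.}
Let $K$, $\varepsilon$, $N$ be given by proposition \ref{count}. By Vitali's
covering lemma there are countably many $\mu$-bends $[u_i,u_i+h_i]$ such that the
intervals $[u_i-4Kh_i,u_i+4Kh_i]$ are disjoint and
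\[
|E_\mu|\le40K\sum_ih_i.
\]
By \eqref{hoelder} and the definition of a bend, $\mu^ph_i\le L\kappa$. Since $W$ is
bounded below, we can define $a'\le a$ and $r_i>0$ by
\[
\int_{a'}^aW=\kappa,\qquad\int_{u_i-r_i}^{u_i}W=\tfrac14\varepsilon\mu^ph_i .
\]
As $\varepsilon<1/L$, all intervals $J_i=[u_i-r_i,u_i]$ lie in $[a',b]$.

The intervals $J_i$ with $r_i<4Kh_i$ are disjoint. So the sum of
$\frac14\varepsilon\mu^ph_i$ over these $i$ is at most $\int_{a'}^bW$.

If $r_i\ge4Kh_i$, let $W_i$ be the mean of $W$ over $J_i$, and put
\[
G_i=\{t\in[u_i-r_i,\,u_i-Kh_i]:W(t)\le4W_i\}.
\]
Then $|G_i|\ge r_i/2$, and \eqref{A1} gives
\[
\int_{G_i}W\ge\frac{r_iW_i}{2B}=\frac{\varepsilon\mu^ph_i}{8B}.
\]
For $t\in G_i$ we have
\[
Kh_i\le u_i-t\le r_i=\frac{\varepsilon\mu^ph_i}{4W_i}\le\frac{\varepsilon\mu^ph_i}{W(t)}.
\]
By proposition \ref{count} with $W_0=W(t)$, almost every $t$ lies in at most $N$ of
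the sets $G_i$. Altogether,
\[
\varepsilon\mu^p\sum_ih_i\le(4+8BN)\int_{a'}^bW=(4+8BN)\Big(\kappa+\int_IW\Big).
\]
This proves \eqref{Emu}, and hence the theorem.
\end{proof}

\begin{corollary} \label{classes}
Let $s$ and $(\sigma,g)$ be as in theorem \ref{main}, let $\bar c:I\to A$ be
continuous, and put $c=\sigma\circ\bar c$. In each of the following cases
$g\circ\bar c$ is absolutely continuous and its derivative lies in weak $L^p$.
\begin{enumerate}
\item $c\in\Lip^s$. Then \eqref{weak} holds with $|I|\,[c]_s^{1/(s-1)}$ in place
of $\int_IW$.
\item $s\ge3$ is an integer and $c^{(s-1)}$ has finite total variation $\Lambda$,
for instance $c\in W^{s,1}$. Then \eqref{weak} holds with
$|I|^{(s-2)/(s-1)}\Lambda^{1/(s-1)}$ in place of $\int_IW$.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine theorem \ref{main} with lemma \ref{control}.
\end{proof}

\begin{corollary} \label{several}
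Let $s$ and $(\sigma,g)$ be as in theorem \ref{main}. Let $\Omega$ be a compact box
in a Euclidean space and $\bar c:\Omega\to A$ continuous. Suppose that
$\sigma\circ\bar c\in C^{m,\beta}(\Omega)$, or that $s\ge3$ is an integer and
$\sigma\circ\bar c\in W^{s,1}(\Omega)$. Then $g\circ\bar c\in W^{1,q}(\Omega)$ for
all $q<p$, and its gradient lies in weak $L^p$.
\end{corollary}

\begin{proof}
Apply corollary \ref{classes} on almost every line parallel to a coordinate axis,
and integrate \eqref{weak} over the remaining variables. In the first case the
right-hand side is bounded uniformly. In the second case it is at most a constant
times $\lambda^{-p}\|\sigma\circ\bar c\|^{1/(s-1)}$, with the $W^{s,1}$-norm taken
on the line, and this is integrable. The characterization of Sobolev functions by
absolute continuity on lines finishes the proof.
\end{proof}

\begin{example*}
The exponent $p$ cannot be improved. For $\sigma(x)=x^s$ on $[0,1]$, the curve
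$c(t)=t$ has the lift $t^{1/s}$, whose derivative is not in $L^p$. Definability
cannot be omitted, since there are nowhere differentiable H\"older functions.
\end{example*}

\section{The exact threshold} \label{secopt}

In this section $A$ is compact and of positive dimension, $\sigma$ has finite
fibers, and $\ell=\ell(\sigma)$.

\begin{proposition} \label{counter}
Let $1\le s<\ell$. There is a continuous curve $\bar c:\R\to A$ of infinite length,
constant on each side of a compact interval, such that
$\sigma\circ\bar c\in\Lip^s$.
\end{proposition}

\begin{proof}
We may increase $s$ and assume $s>1$, so that $m\ge1$. We use the following
elementary fact. Let $\phi$ be a $C^{m+2}$-function on an open interval of length
$3\delta$, with oscillation at most $\eta$, whose derivatives of orders
$1,\ldots,m+2$ do not change sign. Then
\begin{equation} \label{interior}
|\phi^{(j)}|\le C_m\,\eta\,\delta^{-j}\quad\text{on the middle third},
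\qquad1\le j\le m+1.
\end{equation}
Indeed, $|\phi^{(j)}|$ is monotone. So $\delta'|\phi^{(j)}(t)|$ is at most the
oscillation of $\phi^{(j-1)}$ on $[t-\delta',t+\delta']$, and we can use induction
on $j$ with $\delta'=\delta/(2m+2)$.

\emph{Step 1: Two families of paths.}
By \eqref{omega} there is an $\epsilon>0$ such that, for all small $\eta$, some
coordinate function takes all values in an interval of length
$\epsilon\eta^{1/\ell}$ on some set $\{x\in A:|\sigma(x)-y|\le\eta\}$. Definable
choice gives a definable family of mappings $\gamma_\eta$ from $[0,1]$ into these
sets, along which that coordinate is affine with slope $\epsilon\eta^{1/\ell}$.

By \ref{facts}(b) there is a subinterval, of length bounded below, on which
$\gamma_\eta$ is continuous and \eqref{interior} applies to the components of
$\sigma\circ\gamma_\eta$. Choose it definably in $\eta$, restrict to its middle
third, and reparameterize affinely. With a smaller $\epsilon$ we obtain a definable
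family of paths $\gamma_\eta:[0,1]\to A$ such that
\[
|\gamma_\eta(1)-\gamma_\eta(0)|\ge\epsilon\eta^{1/\ell},\qquad
|(\sigma\circ\gamma_\eta)^{(j)}|\le C\eta\quad(1\le j\le m+1).
\]
The diameter of $\gamma_\eta$ is at most $\omega(\eta)$, which tends to $0$.

The definable curve $x(\eta)=\gamma_\eta(0)$ is continuous for small $\eta$ and has
a limit $x_0\in A$. By \ref{facts}(d),
$|\sigma(x(\eta))-\sigma(x_0)|\le C\eta^r$ for some $r>0$. The path
$\alpha_\eta(\tau)=x(\eta-\tau\eta/2)$, $0\le\tau\le1$, joins $x(\eta)$ to
$x(\eta/2)$. For small $\eta$, \eqref{interior} on $(0,3\eta/2)$ gives
\[
|(\sigma\circ\alpha_\eta)^{(j)}|\le C\eta^r\qquad(1\le j\le m+1).
\]

\emph{Step 2: The curve.}
Fix a smooth nondecreasing $\chi:[0,1]\to[0,1]$ which is $0$ near $0$ and $1$ near
$1$. Consider a path whose $\sigma$-image has derivatives of orders $1,\ldots,m+1$
bounded by $C\varrho$. Run through it in time $\varrho^{1/s}$, with the parameter
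$\chi(\varrho^{-1/s}t)$. The resulting $\sigma$-image is constant near both ends,
its $j$-th derivative is $O(\varrho^{1-j/s})$, and its seminorm $[\,\cdot\,]_s$ is
bounded independently of $\varrho$.

For $\eta=2^{-k}$, $k=k_0,k_0+1,\ldots$, run in this way
$\lceil\eta^{-1/\ell}\rceil$ times back and forth along $\gamma_\eta$, with
$\varrho=\eta$. Then run once along $\alpha_\eta$, with $\varrho=\eta^r$. The total
time is finite, because $1/s>1/\ell$. Let $\bar c$ be constant before the start and
equal to $x_0$ after the end. Then $\bar c$ is continuous. Each stage has length at
least $2\epsilon$, so $\bar c$ has infinite length.

The derivatives of $\sigma\circ\bar c$ of orders $1,\ldots,m$ vanish at all junctions
and tend to $0$ at the final time. The $m$-th derivative is $\beta$-H\"older on each
piece, with a uniform constant. Hence $\sigma\circ\bar c\in\Lip^s$.
\end{proof}

\begin{theorem} \label{exact}
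Let $A$ be a compact definable set of positive dimension, and let
$\sigma:A\to\R^n$ be continuous and definable with finite fibers. For $s\ge1$ the
following conditions are equivalent:
\begin{enumerate}
\item $s\ge\ell(\sigma)$.
\item Every continuous lift of every $\Lip^s$-curve has finite length.
\item Every continuous lift of every $\Lip^s$-curve is absolutely continuous.
\item Every continuous lift of every $\Lip^s$-curve is absolutely continuous, with
derivative in weak $L^{\ell/(\ell-1)}$, or in $L^\infty$ if $\ell=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $s\ge\ell$, then $\Lip^s\subseteq\Lip^\ell$ on compact intervals. For $\ell>1$,
(4) follows from proposition \ref{ell} and corollary \ref{classes}, applied with the
exponent $\ell$ and $g=\mathrm{id}_A$. For $\ell=1$ it follows directly from
$(\H_1)$. Clearly (4) implies (3), and (3) implies (2). Finally (2) implies (1), by
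proposition \ref{counter}.
\end{proof}

\begin{example*}
The finiteness of the fibers cannot be omitted, even if we ask for only one good
lift. Let $\sigma(x_1,x_2)=(x_1,x_1x_2)$ on $[-1,1]^2$. The curve
$\bar c(t)=(e^{-1/t},t\sin\frac1t)$, $0\le t\le1$, has infinite length. It is the
only continuous lift of the $C^\infty$-curve $\sigma\circ\bar c$.
\end{example*}

\section{H\"older mappings and roots of polynomials} \label{secappl}

\begin{corollary} \label{superpos}
Let $X\subseteq\R^n$ be definable, and let $g:X\to\R^k$ be definable and H\"older
of order $1/s$, where $s>1$ and $t\mapsto t^s$ is definable. For every
$\Lip^s$-curve $c$ in $X$, the composite $g\circ c$ is absolutely continuous, with
derivative in weak $L^{s/(s-1)}$.
\end{corollary}

\begin{proof}
Use example \ref{propH}(a) and corollary \ref{classes}.
\end{proof}

For $g(y)=|y|^{1/s}$ on $\R$ this is the result of \cite{GG}. By the {\L}ojasiewicz
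inequality, every continuous semialgebraic or subanalytic mapping on a compact set
is H\"older of some order. So \emph{every such mapping is absolutely continuous along
all sufficiently smooth curves}. This applies, for instance, to the solution of a
semialgebraic system of equations and inequalities, or to the minimizer in a
semialgebraic optimization problem, whenever it depends continuously on a parameter
in a compact semialgebraic set.

\begin{example*}
Positive semidefinite Hermitian matrices satisfy
$\|X^{1/s}-Y^{1/s}\|\le\|X-Y\|^{1/s}$, see \cite[X.1]{Bh}. So for every $s>1$ and
every $\Lip^s$-curve $X(t)$ of such matrices, the curve $X(t)^{1/s}$ is absolutely
continuous with derivative in weak $L^{s/(s-1)}$. Nothing is assumed about the
eigenvectors, which need not admit a continuous choice.
\end{example*}

\begin{corollary} \label{roots}
Let $z:I\to\C$ be a continuous root of $z^n+\sum_{j=1}^ny_j(t)z^{n-j}$, where
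$n\ge3$ and all $y_j\in W^{n,1}(I,\C)$. More generally, it suffices that all
$y_j^{(n-1)}$ have bounded variation. Then $z$ is absolutely continuous, and $z'$
lies in weak $L^{n/(n-1)}$.
\end{corollary}

\begin{proof}
Use example \ref{propH}(b) and corollary \ref{classes}(2).
\end{proof}

Corollary \ref{classes}(1) gives the same conclusion for $n=2$ and
$y_j\in C^{1,1}$. Together these statements contain the $W^{1,q}$-regularity of
roots proved in \cite{PRopt}.

\section{Representations of compact Lie groups} \label{secrep}

Let $\rho:G\to O(V)$ be a representation of a compact Lie group, $V\ne0$, and let
$\sigma:V\to\R^n$ and $d$ be as in the introduction. All sets in this section are
semialgebraic. The orbit space carries the metric $D(x,y)=\min_{g\in G}|x-gy|$.

The fibers of $\sigma$ are infinite in general, so we first realize the orbit space
in a Euclidean space. For finite groups compare \cite{EB}; the passage from the
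sphere to $V$ is as in \cite{CIM}. The symbol $\asymp$ means that two quantities
are comparable up to constant factors.

\begin{lemma} \label{embed}
There is a $G$-invariant semialgebraic mapping $\iota$ from $V$ to a Euclidean space
with $|\iota(x)-\iota(y)|\asymp D(x,y)$.
\end{lemma}

\begin{proof}
We use induction on $\dim V$, for all compact groups at once; the case $V=0$ is
trivial. Let $|v|=1$, and let $N_v$ be the normal space of the orbit at $v$, with the
orbit metric $D_v$ of the isotropy group $G_v$. This group fixes $v\in N_v$. The
induction hypothesis for the orthogonal complement of $v$ in $N_v$ therefore yields
a mapping $\iota^0_v$ as required for $G_v$ acting on $N_v$.

By the slice theorem, $[g,x]\mapsto g(v+x)$ is an equivariant diffeomorphism from a
neighborhood of the zero section of $G\times_{G_v}N_v$ onto a neighborhood of $Gv$.
Give the former space the quotient of an invariant product metric on $G\times N_v$.
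Then the distance of the orbits of $[1,x]$ and $[1,y]$ is $D_v(x,y)$. Near the
compact orbit the diffeomorphism is bi-Lipschitz, so
$D(v+x,v+y)\asymp D_v(x,y)$ for small $x,y\in N_v$. Thus
$\iota_v(g(v+x))=\iota^0_v(x)$ has the required properties on some set
$\{D(\cdot,v)\le3r_v\}$.

Cover the unit sphere by finitely many sets $\{D(\cdot,v)<r_v\}$. For these $v$ put
$\chi_v=\min\{1,\max\{0,3-D(\cdot,v)/r_v\}\}$. Let $E$ be the mapping on the sphere
with the components $\chi_v\iota_v$ and $D(\cdot,v)$. It is Lipschitz with respect
to $D$. For the lower bound let $D(x,v)<r_v$. If $D(y,v)\le2r_v$, use the component
$\chi_v\iota_v$. Otherwise $D(y,v)-D(x,v)\ge r_v\ge\frac12r_vD(x,y)$.

Finally put $\iota(x)=|x|\,(1,E(x/|x|))$ and $\iota(0)=0$. Both
$|\iota(x)-\iota(y)|$ and $D(x,y)$ are comparable to
$\big||x|-|y|\big|+\min\{|x|,|y|\}\,D(x/|x|,y/|y|)$.
\end{proof}

Let $A$ be the image under $\iota$ of the closed unit ball of $V$. Then $\sigma$
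induces an injective continuous semialgebraic mapping $A\to\R^n$. We denote its
exponent by $\ell(\rho)$. Thus $\ell(\rho)$ is the least $s$ such that
$\diam_D\Gamma\le\mathrm{const}\cdot(\diam\sigma(\Gamma))^{1/s}$ for all connected
subsets $\Gamma$ of the unit ball of $V/G$. Let $k(\rho)$ be the least $k$ such that
the invariants of degree at most $k$ determine every orbit up to finitely many
possibilities.

\begin{theorem} \label{reps}
Let $s\ge1$. If $s\ge\ell(\rho)$, then every $\Lip^s$-curve $c:I\to\sigma(V)$ has an
absolutely continuous lift to $V$. If $s<\ell(\rho)$, then there is a $\Lip^s$-curve
in $\sigma(V)$ all of whose lifts have infinite length. The number $\ell(\rho)$ is
rational, and
\[
k(\rho)\le\ell(\rho)\le d.
\]
\end{theorem}

\begin{proof}
Let $s\ge\ell(\rho)$. By homogeneity we may assume that $c$ lies in the image of the
unit ball. Theorem \ref{exact} and lemma \ref{embed} give $\phi\in L^1(I)$ such that
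the orbits $c(t)$ and $c(t')$ have distance at most $\int_t^{t'}\phi$ for $t<t'$.
Given a partition $(t_j)$ of $I$, choose successively points in the orbits $c(t_j)$
that realize the distances of consecutive orbits, and join them by segments. As the
mesh tends to $0$, a subsequence of these polygons converges, by the
Arzel\`a--Ascoli argument. The limit is a lift with
$|\bar c(t')-\bar c(t)|\le\int_t^{t'}\phi$.

For $s<\ell(\rho)$, proposition \ref{counter} gives a $\Lip^s$-curve of infinite
length with respect to $D$. All its lifts have infinite length. Since
$\Lip^d$-curves have locally Lipschitz lifts \cite[Theorem 1]{PRlift}, this also
proves $\ell(\rho)\le d$.

The invariants of degree less than $k=k(\rho)$ are constant on an infinite
semialgebraic set of orbits, hence on a compact connected set $\Gamma\subseteq V/G$
with more than one point. For small $r>0$ we have $\diam_D(r\Gamma)=r\diam_D\Gamma$
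and $\diam\sigma(r\Gamma)=O(r^k)$. So $\ell(\rho)\ge k$.
\end{proof}

\subsection{Reflection groups and their rotation subgroups} \label{table}
Let $\W$ be an irreducible finite reflection group of rank $r\ge2$ with Coxeter
number $h$, and let $\W^+$ be its rotation subgroup. The largest degree of a basic
invariant of $\W$ is $h$. Moreover,
$\R[V]^{\W^+}=\R[V]^{\W}\oplus J\,\R[V]^{\W}$, where $J$ has degree $rh/2\ge h$; see
\cite[Chapter 3]{Hu}. So $d=h$ for $\W$, and $d=rh/2$ for $\W^+$.

For both groups the invariants of degree less than $h$ are polynomials in at most
$r-1$ basic invariants of $\W$. Hence $k(\rho)\ge h$. On the other hand, a continuous
lift of a $\Lip^h$-curve in $V/\W^+$ is also a lift of a $\Lip^h$-curve in $V/\W$.
It is therefore locally Lipschitz, by \cite[Corollary 1]{PRlift}. Theorem \ref{reps}
now gives $\ell(\rho)=h$ for both groups. The table lists some cases.

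\begin{center}
\begin{tabular}{|l||c|c|}
\hline
$\rho:G\to O(V)$ & $d$ & $\ell(\rho)$\\
\hline\hline
reflection group $\W$ & $h$ & $h$\\
\hline
plane rotations of order $n\ge3$ & $n$ & $n$\\
\hline
rotations of the tetrahedron & $6$ & $4$\\
\hline
rotations of the cube & $9$ & $6$\\
\hline
rotations of the icosahedron & $15$ & $10$\\
\hline
alternating group of degree $n\ge3$ & $n(n-1)/2$ & $n$\\
\hline
rotation subgroup of $E_8$ & $120$ & $30$\\
\hline
\end{tabular}
\end{center}

\begin{remark*}
In every row $\ell(\rho)$ is also the exact threshold for Lipschitz lifts. The tables
in \cite{KLMR3} concern lifts that are differentiable at every point, which is a
stronger requirement.
\end{remark*}

\end{document}
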